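\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand\F{{\mathbb{F}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\IP{\textup{IP}}
\newcommand\DISJ{\textup{DISJ}}
\newcommand\AM{\textup{AM}}
\newcommand\rank{\operatorname{rank}}

\begin{document}

\title{A Hierarchy Theorem for Alternating Communication Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every additional alternation increases the power of
two-party communication protocols of cost $O(\log^\lambda n)$, for each
fixed $\lambda>0$. More precisely, for every $k \ge 2$ and infinitely
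many $c$ there is a function whose $\Pi_k$ cost is at most $c$ and whose
$\Sigma_k$ cost is $\Omega(c^{2k/(2k-1)})$. This is a superpolynomial
separation in formula size. We also show that Arthur--Merlin protocols
for set disjointness with error $1/n$ have cost $\Omega(\log^{3/2} n)$
for infinitely many $n$. The proofs use one external result, the recent
Euclidean flat theorem for tensors. They do not separate the classes
obtained by taking the union over all $\lambda$.
\end{abstract}

\section{Introduction}

A basic question about any model of computation with alternating
quantifiers is whether each new quantifier adds power. For Boolean
circuits the answer is yes, by the depth hierarchy theorems of Sipser
\cite{Si} and H{\aa}stad \cite{H}.

In 1986, Babai, Frankl, and Simon \cite{BFS} introduced alternation into
communication complexity. A $\Sigma_k$ protocol of cost $c$ is a formula
with $k$ alternating layers of OR and AND gates of fan-in $2^c$, with an
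OR at the top. Its inputs are single conjunctions or disjunctions of an
\emph{arbitrary} function of Alice's input $x$ with an \emph{arbitrary}
function of Bob's input $y$. A $\Pi_k$ protocol has an AND at the top.
The same formulas are studied in graph complexity \cite{PRS,J}. The
equality function separates $\Sigma_1$ from $\Pi_1$, but the
corresponding question for every higher level has remained open (see
\cite{GPW}). We know of no earlier result that rules out converting every
$\Pi_2$ protocol into a $\Sigma_2$ protocol with only a constant factor
increase in cost.

The obstacle has been a lack of lower bounds of any kind. Razborov
\cite{R89} (see also \cite{W}) showed that they would follow from
sufficiently rigid matrices, and Alman and Chen \cite{AC} constructed
such matrices with the help of an NP oracle. Very recently, a preprint of
OpenAI \cite{O} showed that Euclidean distances are realized by points of
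Strassen's asymptotic spectrum of tensors \cite{St}. This \emph{flat
theorem} has already been applied to depth-two linear circuits \cite{Y}
and to general arithmetic circuits \cite{NW}, and it yields rigidity
bounds of the kind that Razborov's argument requires. By itself, however,
rigidity cannot distinguish $\Sigma_k$ from $\Pi_k$, because negating a
function changes the rank of its matrix by at most one.

In this paper we separate $\Sigma_k$ from $\Pi_k$ for every $k$. We show
that converting one into the other can raise the cost from $c$ to
$\Omega(c^{2k/(2k-1)})$ (Theorem~\ref{theorem:main}). At the second
level, formulas of size $s$ thus become formulas of size
$s^{\Omega(\log^{1/3} s)}$. It follows that for each $\lambda>0$ the
protocols of cost $O(\log^\lambda n)$ on $n$-bit inputs form an infinite
hierarchy. The case $\lambda=1$ is a depth hierarchy theorem for formulas
of polynomial size, and it is witnessed by a read-once formula. The same
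method gives a superlogarithmic lower bound for Arthur--Merlin protocols
that compute set disjointness with error $1/n$
(Theorem~\ref{theorem:am}).

The proof is indirect. The inner product of two long strings can be
computed by guessing the inner products of their blocks and checking all
the guesses, which ordinarily uses one more alternation. If negation were
cheap, we could remove that alternation and repeat the construction
indefinitely, and eventually we would obtain protocols for the inner
product that violate the rigidity bound. The guess-and-check construction
is the standard one for parity (see \cite{H}). Iterating a hypothetical
simulation until it contradicts a known lower bound is likewise an old
idea, which appears for example in the work of Kannan \cite{K} and of
Allender and Kouck\'y \cite{AK}.

Our results fall short of the question in \cite{BFS} as it is usually
stated. There the cost may be any power of $\log n$, so a separation
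requires a superpolynomial gap in cost, whereas our gap in cost is
polynomial. Our lower bounds also hold only for infinitely many input
lengths. Finally, they depend on the flat theorem, which is at present a
preprint. We state it as Theorem~\ref{theorem:flat} and do not reprove
it. Everything else is proved in full.

\paragraph{Outline.}
The remainder of this section defines the protocols and states the flat
theorem. Section~\ref{section:levels} proves the hierarchy theorem, and
Section~\ref{section:am} treats Arthur--Merlin protocols. Both use a
lower bound for the inner product, Theorem~\ref{theorem:ip}. We reduce it
to a rigidity bound in Section~\ref{section:rank}, following Razborov,
and derive that bound from the flat theorem in
Section~\ref{section:crossing}. We claim no priority for these last two
steps, which are included because we need the precise exponent.

\subsection{Preliminaries and notation}

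All logarithms have base $2$, and costs are positive integers. The word
\emph{function}, without qualification, refers to a map
$f \colon X \times Y \to \{0,1\}$ with $X$ and $Y$ finite, which we
identify with its matrix. A function \emph{on $\ell$ bits} has
$X=Y=\{0,1\}^\ell$. A \emph{rectangle} is the indicator function of a set
$A \times B$, possibly empty. The inner product function on $m$ bits is
$\IP_m(x,y) = x \cdot y \bmod 2$.

\begin{definition}
Let $\Pi_0[c]$ be the class of rectangles. For $k \ge 1$, let
$\Sigma_k[c]$ consist of the disjunctions of at least one and at most
$2^c$ members of $\Pi_{k-1}[c]$, and let $\Pi_k[c]$ consist of the
negations of the members of $\Sigma_k[c]$. The \emph{$\Sigma_k$ cost} of
$f$, written $\Sigma_k(f)$, is the least $c$ for which
$f \in \Sigma_k[c]$. The \emph{$\Pi_k$ cost} of $f$ is
$\Sigma_k(\neg f)$.
\end{definition}

In \cite{BFS} the cost is the total length of the $k$ quantified strings,
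which differs from ours by at most a constant factor. Throughout the
paper $k$ is fixed, and implied constants may depend on it.

\begin{lemma} \label{lemma:closure}
Let $k \ge 1$.
\begin{enumerate}
\item The classes $\Sigma_k[c]$ and $\Pi_k[c]$ grow with $c$, and they
are closed under substitutions $f(x,y) \mapsto f(\sigma(x),\tau(y))$.
\item A disjunction of at most $2^t$ members of $\Sigma_k[c]$ is in
$\Sigma_k[c+t]$, and a conjunction of at most $2^t$ members of $\Pi_k[c]$
is in $\Pi_k[c+t]$.
\item Both $\Sigma_k[c]$ and $\Pi_k[c]$ are contained in
$\Sigma_{k+1}[c]$, and every function on $\ell \ge 1$ bits is in
$\Sigma_k[\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements and the inclusion
$\Pi_k[c] \subseteq \Sigma_{k+1}[c]$ are immediate from the definition.
The negation of a rectangle is a disjunction of two rectangles, so
$\Pi_0[c] \subseteq \Pi_1[c]$, and induction gives
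$\Sigma_k[c] \subseteq \Sigma_{k+1}[c]$. A function on $\ell$ bits is the
disjunction of its $2^\ell$ rows, each of which is a rectangle.
\end{proof}

Each class $\Pi_k[c]$ has a complete member. Let
$S_{0,c}(x,y) = x \wedge y$ on one bit, and let $S_{k,c}$ be the negated
disjunction (NOR) of $2^c$ copies of $S_{k-1,c}$ on disjoint variables.
Thus $S_{k,c}$ is a read-once formula on $2^{kc}$ bits, a two-party
version of Sipser's function, and $S_{1,c}$ is the set disjointness
function $\DISJ_{2^c}$.

\begin{lemma} \label{lemma:complete}
A function is in $\Pi_k[c]$ iff it has the form
$S_{k,c}(\sigma(x),\tau(y))$.
\end{lemma}

\begin{proof}
By definition, the members of $\Pi_k[c]$ are the functions computed by
trees with $k$ layers of NOR gates and with rectangles $A_u \times B_u$
at the leaves $u$. By repeating subtrees we can make every fan-in exactly
$2^c$. Now let $\sigma(x)_u$ and $\tau(y)_u$ indicate whether
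$x \in A_u$ and whether $y \in B_u$. Conversely, any $\sigma$ and $\tau$
define such a tree.
\end{proof}

\subsection{Background}

Here we collect the facts about tensors that are needed in
Section~\ref{section:crossing}.

Fix a field $\F$ and a finite set $Z$ of at least two \emph{sites}. A
\emph{tensor on $Z$} is an element of $\bigotimes_{p \in Z} V_p$, where
the $V_p$ are finite-dimensional vector spaces over $\F$. We write
$S \le T$, and call $S$ a \emph{restriction} of $T$, if $S$ is obtained
from $T$ by applying a linear map at each site. The direct sum
$S \oplus T$ and the product $S \otimes T$ are formed site by site, so
they are again tensors on $Z$. Let
$\langle r \rangle = \sum_{i=1}^r \bigotimes_{p \in Z} e_i$. For distinct
sites $p$ and $q$, the \emph{wire} $W_{pq}(r)$ is the tensor
$\sum_{i=1}^r e_i \otimes e_i$ placed at $p$ and $q$, with the
one-dimensional space $\F$ at every other site.

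\begin{definition}[\cite{St}]
A \emph{spectral point} is a map $\phi$ from tensors on $Z$ to
nonnegative real numbers such that $\phi(\langle 1 \rangle)=1$,
$$
\phi(S \oplus T) = \phi(S)+\phi(T), \qquad
\phi(S \otimes T) = \phi(S)\phi(T),
$$
and $\phi(S) \le \phi(T)$ whenever $S \le T$.
\end{definition}

\begin{theorem}[Flat theorem \cite{O}] \label{theorem:flat}
For every field $\F$ and every finite set $Z \subseteq \R^2$ with
$|Z| \ge 2$, there are a spectral point $\phi$ on tensors on $Z$ and a
number $\delta>0$ such that
$$
\delta \log \phi(W_{pq}(2)) = |p-q|
$$
for all distinct $p,q \in Z$, where $|p-q|$ is the Euclidean distance.
\end{theorem}

This is the planar case of Theorem~1.2 in \cite{O}, restricted to a
finite set of sites. We follow the restatements in Section~10.2 of
\cite{Y} and Theorem~2.1 of \cite{NW}, with the normalization from
Section~4 of \cite{BT}. We will use it only for $\F=\F_3$.

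\section{Separating adjacent levels} \label{section:levels}

The only lower bound needed in this section and the next is the following
one, which is proved in Sections~\ref{section:rank}
and~\ref{section:crossing}.

\begin{theorem} \label{theorem:ip}
For each $k \ge 1$ there is a constant $\gamma_k$ with the following
property. If some member of $\Sigma_k[c]$ differs from $\IP_m$ on at most
a $2^{-23}$ fraction of the inputs, then $m \le \gamma_k c^{2k}$.
\end{theorem}

\subsection{The cost of negation}

Fix $k \ge 2$. Let $g(c)$ be the largest $\Sigma_k$ cost of a function in
$\Pi_k[c]$ on at most $c^{2k+2}$ bits. It is finite by
Lemma~\ref{lemma:closure}. (The limit on the number of bits only
strengthens a lower bound on $g$, and it will be useful in
Corollary~\ref{corollary:hierarchy}.)

Call a pair $(m,c)$ \emph{feasible} if both $\IP_m$ and its negation lie
in $\Sigma_k[c]$. Equivalently, both lie in $\Pi_k[c]$. This equivalence
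is what allows the next lemma to be applied repeatedly.

\begin{lemma} \label{lemma:step}
Suppose $(m,c)$ is feasible, $1 \le t \le 2^c$, and
$mt \le (2c)^{2k+2}$. Then $(mt,\,g(2c)+t)$ is feasible.
\end{lemma}

\begin{proof}
Divide $x,y \in \{0,1\}^{mt}$ into blocks $x_1,\dots,x_t$ and
$y_1,\dots,y_t$ of length $m$. For $v \in \{0,1\}^t$, let
$$
E_v(x,y) = \bigwedge_{j=1}^t \big[\IP_m(x_j,y_j) = v_j\big].
$$
Each of the $t$ conditions is in $\Pi_k[c]$, so $E_v \in \Pi_k[2c]$ by
Lemma~\ref{lemma:closure}. Since $E_v$ is a function on at most
$(2c)^{2k+2}$ bits, it is in $\Sigma_k[g(2c)]$. Now $\IP_{mt}$ is the
disjunction of the functions $E_v$ with $v$ of odd weight, and its
negation is the disjunction of those with $v$ of even weight. Hence both
are in $\Sigma_k[g(2c)+t]$.
\end{proof}

\begin{theorem} \label{theorem:main}
For each $k \ge 2$ there is a constant $\eta>0$ such that, for infinitely
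many $c$, some function $f \in \Pi_k[c]$ on at most $c^{2k+2}$ bits
satisfies
$$
\Sigma_k(f) \ge \eta\, c^{2k/(2k-1)}.
$$
\end{theorem}

\begin{proof}
Set $b = 2k/(2k-1)$, so that $1 < b \le 4/3$. If the theorem is false,
then $g(c) = o(c^b)$. Given $c$, define
$$
c' = \lfloor c^b/2 \rfloor \qquad \textup{and} \qquad
t = \lfloor c'/2 \rfloor.
$$
There is an integer $c_0 \ge 1$ such that every $c \ge c_0$ satisfies
$$
c' \ge c, \qquad c'/3 \le t \le 2^c, \qquad
\gamma_k c^{2k} t \le (2c)^{2k+2}, \qquad g(2c) \le c'/2.
$$

Suppose $(m,c)$ is feasible and $c \ge c_0$. Theorem~\ref{theorem:ip}
gives $m \le \gamma_k c^{2k}$, so Lemma~\ref{lemma:step} applies. Because
$g(2c)+t \le c'$, it shows that $(mt,c')$ is feasible. Furthermore,
$(c')^{2k-1} \le c^{2k}/2^{2k-1}$, and therefore
$$
\frac{mt}{(c')^{2k}} \ge \frac{m}{3(c')^{2k-1}}
\ge \frac{2^{2k-1}}{3} \cdot \frac{m}{c^{2k}}
\ge 2 \cdot \frac{m}{c^{2k}}.
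$$

The pair $(1,c_0)$ is feasible by Lemma~\ref{lemma:closure}, and since
$c' \ge c$ we can repeat this step as often as we like. We obtain
feasible pairs for which $m/c^{2k}$ is arbitrarily large, contrary to
Theorem~\ref{theorem:ip}.
\end{proof}

\subsection{The hierarchy}

For $\lambda>0$, let $\Sigma_k^{\textup{cc}}(\lambda)$ be the class of
sequences $(f_n)$, with $f_n$ a function on $n$ bits, whose $\Sigma_k$
cost is $O(\log^\lambda n)$. Define $\Pi_k^{\textup{cc}}(\lambda)$ in the
same way. The classes of \cite{BFS} are the unions of these over all
$\lambda$.

\begin{corollary} \label{corollary:hierarchy}
For every $\lambda>0$ and every $k \ge 2$,
$$
\Sigma_k^{\textup{cc}}(\lambda) \ne \Pi_k^{\textup{cc}}(\lambda)
\qquad \textup{and} \qquad
\Sigma_k^{\textup{cc}}(\lambda) \subsetneq
\Sigma_{k+1}^{\textup{cc}}(\lambda).
$$
In fact $\Pi_k^{\textup{cc}}(\lambda) \not\subseteq
\Sigma_k^{\textup{cc}}(\mu)$ whenever $\mu < 2k\lambda/(2k-1)$.
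\end{corollary}

\begin{proof}
For each $c$ supplied by Theorem~\ref{theorem:main}, set
$n = 2^{\lceil c^{1/\lambda} \rceil}$. Then
$c \le \log^\lambda n \le 2^\lambda c$. After passing to a subsequence we
may assume that the values of $n$ are distinct and that
$n \ge c^{2k+2}$. Let $f_n$ be the function from the theorem, padded to
$n$ bits with variables that it ignores. Padding changes neither of its
costs, by closure under substitutions. For all other $n$, let $f_n=0$.
This sequence is in $\Pi_k^{\textup{cc}}(\lambda)$ but not in
$\Sigma_k^{\textup{cc}}(\mu)$. The remaining statements follow by taking
$\mu=\lambda$ and using the inclusions in Lemma~\ref{lemma:closure}.
\end{proof}

When $\lambda=1$ we can name the hard function. By
Lemma~\ref{lemma:complete}, no member of $\Pi_k[c]$ has greater
$\Sigma_k$ cost than $S_{k,c}$, so Theorem~\ref{theorem:main} has the
following consequence:

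\begin{corollary} \label{corollary:sipser}
Let $k \ge 2$ and $n = 2^{kc}$. The function $S_{k,c}$ on $n$ bits has
$\Pi_k$ cost at most $(\log n)/k$, but for infinitely many $c$ its
$\Sigma_k$ cost is $\Omega\big((\log n)^{2k/(2k-1)}\big)$.
\end{corollary}

This applies to ordinary circuits with a powerful bottom layer. For
example, consider a circuit with $s$ gates, consisting of $k$ alternating
layers of OR and AND gates, with an OR at the top, above one layer of
arbitrary symmetric functions of sets of literals. Each symmetric gate
and its negation are disjunctions of at most $2n+1$ rectangles, one for
each possible number of true literals on Alice's side. The circuit
therefore has $\Sigma_k$ cost $O(\log (sn))$, and for infinitely many $c$
it can compute $S_{k,c}$ only if
$s \ge n^{\Omega((\log n)^{1/(2k-1)})}$.

\section{Arthur--Merlin protocols for disjointness} \label{section:am}

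Arthur--Merlin protocols are the randomized version of the first level.
Let $\AM_\varepsilon(f)$ be the least $c$ for which there is a random
member of $\Sigma_1[c]$ that agrees with $f$, at each input, with
probability at least $1-\varepsilon$. For constant $\varepsilon$, the
cost of $\DISJ_n$ is known to lie between $\Omega(\log n)$ and
$O(\sqrt{n} \log n)$ (see \cite{GPW,AW}). We do not improve the lower
bound for constant error, but we do for error $1/n$.

\begin{theorem} \label{theorem:am}
There is a constant $\eta>0$ such that
$\AM_{1/n}(\DISJ_n) \ge \eta \log^{3/2} n$ for infinitely many $n$.
\end{theorem}

The argument is parallel to that of Section~\ref{section:levels}, except
that the number of blocks is limited by the error, which must be reduced
after each step. Set $h(c) = \AM_{2^{-c}}(\DISJ_{2^c})$. By
Lemma~\ref{lemma:complete}, every $f \in \Pi_1[c]$ satisfies
$\AM_{2^{-c}}(f) \le h(c)$. Call $(m,c)$ \emph{$\AM$-feasible} if both
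$\IP_m$ and its negation have Arthur--Merlin protocols of cost at most
$c$ and error at most $c^{-10}$.

\begin{lemma} \label{lemma:amstep}
Suppose $(m,c)$ is $\AM$-feasible and $c$ exceeds a suitable absolute
constant, and let $t = \lfloor c/2 \rfloor$. Then both $\IP_{mt}$ and its
negation have Arthur--Merlin protocols of cost at most $2h(2c)+c+2$ and
error at most $12c^{-18}$.
\end{lemma}

\begin{proof}
Divide the inputs into $t$ blocks as before. For $1 \le j \le t$ and
$e \in \{0,1\}$, sample a function $G_{j,e} \in \Sigma_1[c]$ from the
protocol for the condition $\IP_m(x_j,y_j) \ne e$. For
$v \in \{0,1\}^t$, the function
$$
E_v = \neg \bigvee_{j=1}^t G_{j,v_j}
$$
lies in $\Pi_1[2c]$. Having fixed the functions $G_{j,e}$, we can
therefore sample $E'_v \in \Sigma_1[h(2c)]$ so that it agrees with $E_v$
at each input with probability at least $1-2^{-2c}$. Let $F$ be the
disjunction of the $E'_v$ with $v$ of odd weight. Then
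$F \in \Sigma_1[h(2c)+t]$.

Fix an input $(x,y)$. If every $G_{j,e}$ is correct there and every
$E'_v$ agrees with $E_v$ there, then $F(x,y) = \IP_{mt}(x,y)$. The
probability of error is thus at most
$$
2tc^{-10} + 2^t 2^{-2c} \le 2c^{-9}
$$
when $c$ is large. Now take three independent samples $F_1,F_2,F_3$ and
form their majority
$$
(F_1 \wedge F_2) \vee (F_1 \wedge F_3) \vee (F_2 \wedge F_3).
$$
Its error is at most $3(2c^{-9})^2 = 12c^{-18}$. Because a conjunction of
two rectangles is a rectangle, its $\Sigma_1$ cost is at most
$2(h(2c)+t)+2$. For the negation of $\IP_{mt}$ we use the vectors $v$ of
even weight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:am}]
If $(m,c)$ is $\AM$-feasible and $c \ge 5$, then $c^{-10} \le 2^{-23}$.
By averaging, some member of $\Sigma_1[c]$ satisfies the hypothesis of
Theorem~\ref{theorem:ip}, and hence
\begin{equation} \label{equation:am}
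m \le \gamma_1 c^2.
\end{equation}

If the theorem is false, then $h(c) = o(c^{3/2})$. Set
$c' = \lfloor c^{3/2}/3 \rfloor$ and $t = \lfloor c/2 \rfloor$. Choose
$c_0 \ge 5$ so large that Lemma~\ref{lemma:amstep} applies to every
$c \ge c_0$ and that every such $c$ satisfies
$$
c' \ge c, \qquad t \ge c/3, \qquad 2h(2c)+c+2 \le c', \qquad
12c^{-18} \le (c')^{-10}.
$$
If $(m,c)$ is $\AM$-feasible and $c \ge c_0$, then $(mt,c')$ is
$\AM$-feasible as well, and
$$
\frac{mt}{(c')^2} \ge \frac{mc/3}{c^3/9} = 3 \cdot \frac{m}{c^2}.
$$
Iterating from the pair $(1,c_0)$ contradicts \eqref{equation:am}.
\end{proof}

\section{Using low-rank approximations} \label{section:rank}

In this section and the next, all matrices and tensors are over $\F_3$.
Let $N = 2^m$, and let $H$ be the $N \times N$ Walsh--Hadamard matrix,
with entries $H_{x,y} = (-1)^{x \cdot y}$. We deduce
Theorem~\ref{theorem:ip} from the following rigidity bound.

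\begin{proposition} \label{proposition:rigid}
Let $m \ge 25$. If a matrix $L$ differs from $H$ in at most $2^{-22}N^2$
entries, then $\log \rank L \ge \frac{2}{5}\sqrt{m}$.
\end{proposition}

The upper bounds of Alman and Williams \cite{AlW} show that the order of
growth $\sqrt{m}$ is optimal up to a logarithmic factor. The link between
rigidity and protocols is the next lemma, which is Razborov's argument
\cite{R89} with the polynomials of \cite{R87,Sm}. Using fewer repetitions
at the root than elsewhere saves one factor of $c$.

\begin{lemma} \label{lemma:approx}
Every $f \in \Pi_k[c]$ differs in at most a $2^{-23}$ fraction of its
entries from a matrix of rank $2^{O(c^k)}$.
\end{lemma}

\begin{proof}
Write $f$ as a tree with $k$ layers of NOR gates of fan-in $2^c$ and with
rectangles at the leaves. There are fewer than $2^{kc}$ gates. Replace
each gate, with inputs $z_1,\dots,z_{2^c}$, by the polynomial
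$$
\prod_{j=1}^{t} \bigg(1 - \Big(\sum_{i} a_{ij} z_i\Big)^2\bigg),
$$
where the $a_{ij} \in \F_3$ are independent and uniform. We take $t=24$
at the root and $t = kc+24$ at all other gates.

The polynomial equals $1$ when every $z_i$ vanishes, and otherwise it
equals $0$ with probability $1-3^{-t}$. For a fixed input $(x,y)$, the
probability that some polynomial is wrong on the true values of the
inputs to its gate is therefore at most
$3^{-24} + 2^{kc}3^{-kc-24} \le 2^{-23}$. If none is wrong, then the
composed polynomial equals $f(x,y)$. By averaging, we can fix the
coefficients so that this happens for all but a $2^{-23}$ fraction of the
inputs.

Rank is subadditive under sums and submultiplicative under entrywise
products. If the matrices entering a gate have rank at most $r$, where
$r \ge 1$, then each of the $t$ factors has rank at most
$1+(2^c r)^2 \le (2^{c+1}r)^2$. Thus one layer turns a bound $\ell$ on
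the logarithm of the rank into the bound $2t(\ell+c+1)$. We start with
$\ell=0$ at the leaves. After $j \le k-1$ layers we have
$\ell = O(c^{j+1})$, and since $t$ is constant at the root, the final
bound is $O(c^k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:ip}]
By taking $\gamma_k \ge 25$ we may assume $m \ge 25$. Let
$f \in \Sigma_k[c]$ be the given function, and apply
Lemma~\ref{lemma:approx} to $\neg f$. We obtain a matrix $M$ of rank
$2^{O(c^k)}$ that differs from $\neg\IP_m$ in at most $2^{-22}N^2$
entries. If $J$ denotes the all-ones matrix, then $L = 2M-J$ equals $H$
wherever $M$ equals $\neg\IP_m$. Proposition~\ref{proposition:rigid} now
gives $\sqrt{m} = O(c^k)$.
\end{proof}

\section{The crossing construction} \label{section:crossing}

We are left with Proposition~\ref{proposition:rigid}, which is where the
flat theorem enters. Let $V$ be the vector space with basis $e_x$ for
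$x \in \{0,1\}^m$, and let $X$ be the operator on $V \otimes V$ that
exchanges the two factors. We will show that $X$ is not close in rank to
any short sum of product operators, and then that an approximation of $H$
would provide such a sum.

Given $Z$, $\phi$, and $\delta$ as in Theorem~\ref{theorem:flat}, the
\emph{price} of a tensor $T$ is $P(T) = \delta \log \phi(T)$, with
$P(0) = -\infty$. Prices are monotone under restriction and additive
under products. The following further rules are part of the framework of
\cite{O} (see also \cite{BT}).

\begin{lemma} \label{lemma:prices}
Prices have the following properties.
\begin{enumerate}
\item $P(W_{pq}(r)) = |p-q| \log r$ for every $r \ge 1$.
\item $P(S+T) \le \max(P(S),P(T)) + \delta$ for tensors $S$ and $T$ in
the same space.
\item The number $\delta$ is at most the total length of any spanning
tree on $Z$.
\end{enumerate}
\end{lemma}

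\begin{proof}
For the first property, note that
$$
W_{pq}(2)^{\otimes \lfloor j \log r \rfloor} \le W_{pq}(r)^{\otimes j}
\le W_{pq}(2)^{\otimes \lceil j \log r \rceil}
$$
and let $j \to \infty$. The second holds because $S+T \le S \oplus T$.
For the third, take the product of the wires $W_{pq}(2)$ along the edges
of the tree, and at each site keep only the two basis vectors on which
all the incident indices agree. The result is $\langle 2 \rangle$, whose
price is $\delta$.
\end{proof}

\begin{lemma} \label{lemma:crossing}
Let $m \ge 25$, and suppose that $X = A+B$, where
$A = \sum_{j=1}^R U_j \otimes U'_j$ for some operators $U_j,U'_j$ on $V$
and $\rank B \le 2^{-20}N^2$. Then $\log R \ge \frac{6}{5}\sqrt{m}$.
\end{lemma}

\begin{proof}
Set $\theta = 5/\sqrt{m}$, so that $\theta \le 1$ and $m\theta^2=25$.
Apply Theorem~\ref{theorem:flat} to the six sites
$$
p_\pm = (-2,\pm\theta), \qquad u = (-1,0), \qquad v = (1,0), \qquad
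q_\pm = (2,\pm\theta).
$$
The edges $p_+u$, $p_-u$, $uv$, $vq_+$, and $vq_-$ form a spanning tree,
so $\delta \le 4\sqrt{2}+2 < 8$. We regard an operator on $V \otimes V$
as a tensor with its first input at $p_+$, its second input at $p_-$, its
first output at $q_+$, and its second output at $q_-$. The spaces at $u$
and $v$ are one-dimensional.

The operator $X$ is the product of the two crossing wires
$W_{p_+q_-}(N)$ and $W_{p_-q_+}(N)$, each of length
$2\sqrt{4+\theta^2}$. Since $\sqrt{4+\theta^2} \ge 2+\theta^2/5$ for
$\theta \le 1$,
\begin{equation} \label{equation:X}
P(X) = 4m\sqrt{4+\theta^2} \ge 8m+20.
\end{equation}

The operator $A$ is a restriction of
$W_{p_+q_+}(N) \otimes W_{p_-q_-}(N) \otimes W_{p_+p_-}(R)$. Indeed, the
last wire supplies a common index $j$, according to which the site $p_+$
applies $U_j$ and the site $p_-$ applies $U'_j$. Hence
\begin{equation} \label{equation:A}
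P(A) \le 8m + 2\theta \log R.
\end{equation}

The operator $B$ factors through a space of dimension $2^{2m-20}$. It is
therefore a restriction of
$$
W_{p_+u}(N) \otimes W_{p_-u}(N) \otimes W_{uv}(2^{2m-20}) \otimes
W_{vq_+}(N) \otimes W_{vq_-}(N),
$$
obtained by contracting the three wire ends at $u$ with the first map in
the factorization and those at $v$ with the second. Using
$\sqrt{1+\theta^2} \le 1+\theta^2/2$, we find that
\begin{equation} \label{equation:B}
P(B) \le 4m\sqrt{1+\theta^2} + 2(2m-20) \le 8m+10.
\end{equation}

By \eqref{equation:X} and Lemma~\ref{lemma:prices}, at least one of
$P(A)$ and $P(B)$ exceeds $8m+12$. By \eqref{equation:B} it must be
$P(A)$, and then \eqref{equation:A} gives
$\log R \ge 6/\theta = \frac{6}{5}\sqrt{m}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:rigid}]
We use the familiar expression for a swap as three controlled additions.
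For an $N \times N$ matrix $M$, let $D_M$ be the diagonal operator on
$V \otimes V$ that multiplies $e_x \otimes e_y$ by $M_{x,y}$. Because
$H^2 = NI$ and $N \ne 0$ in $\F_3$, the matrix $H$ is invertible. Define
$$
C_1 = (I \otimes H^{-1}) D_H (I \otimes H) \qquad \textup{and} \qquad
C_2 = (H^{-1} \otimes I) D_H (H \otimes I).
$$
The identity $H_{x,z}H_{y,z} = H_{x+y,z}$, in which the addition of
strings is modulo $2$, shows that
$$
C_1(e_x \otimes e_y) = e_x \otimes e_{x+y} \qquad \textup{and} \qquad
C_2(e_x \otimes e_y) = e_{x+y} \otimes e_y.
$$
Consequently $X = C_1C_2C_1$.

Let $r = \rank L$, and define $A_1$ and $A_2$ by putting $D_L$ in place
of $D_H$ in the formulas for $C_1$ and $C_2$. Writing $L$ as a sum of $r$
matrices of rank one expresses $D_L$, and hence each $A_i$, as a sum of
$r$ product operators. Thus $A = A_1A_2A_1$ is a sum of $r^3$ product
operators.

The rank of $C_i-A_i$ equals that of $D_H-D_L$, which is the number of
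entries in which $H$ and $L$ differ. Since
$$
X - A = (C_1-A_1)C_2C_1 + A_1(C_2-A_2)C_1 + A_1A_2(C_1-A_1),
$$
the rank of $X-A$ is at most $3 \cdot 2^{-22}N^2 \le 2^{-20}N^2$.
Lemma~\ref{lemma:crossing} gives $3 \log r \ge \frac{6}{5}\sqrt{m}$,
which is the stated bound.
\end{proof}

\end{document}
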